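\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quest}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tF}{\widetilde{F}}

\begin{document}

\title[Planar self-affine sets and piecewise affine repellers]{The Hausdorff dimension of planar self-affine sets and of piecewise affine repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

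\begin{abstract}
We prove that the Hausdorff dimension of every self-affine set in the plane is the supremum of the dimensions of its ergodic measures. No separation, irreducibility or domination is assumed. By a theorem of Das and Simmons, the statement is false in $\R^3$. The same method answers Barnsley's question for monochrome pictures. We give a formula for the Hausdorff dimension of the repeller of a dominated piecewise affine skew product with one-dimensional fibre. The base may have any dimension and need not be Markov, and arbitrary exact overlaps are allowed.
\end{abstract}

\maketitle

\section{Introduction and Statements}

Self-affine carpets, graphs of fractal interpolation functions and pictures decoded from a fractal image code are all assembled from affine copies of themselves, or of some of their parts. The dimension of such a set is usually found in two steps. The natural cover bounds it from above by the root of a pressure function, and invariant measures are then shown to reach this bound. The second step requires a hypothesis which prevents the copies from lining up. If they do line up, as in the carpets of Bedford \cite{Be} and McMullen \cite{Mc}, the root of the pressure is in general too large. In this paper we allow arbitrary alignments and arbitrary overlaps.

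Our starting point is the work of B\'ar\'any, Rams and Simon \cite{BRS} on Barnsley's problem of finding the Hausdorff dimension of a decoded picture. Under hypotheses of the above kind, they identified it with the supremum of the Lyapunov dimensions of the ergodic measures. Without such hypotheses, the Lyapunov dimension has to be replaced by the true one. This leads to an older problem, surveyed by Gatzouras and Peres \cite{GP}.

\begin{quest}
Is the Hausdorff dimension of a self-affine set, or of a piecewise affine repeller, the supremum of the dimensions of its ergodic measures? If so, how can it be computed?
\end{quest}

Das and Simmons \cite{DS} showed that the answer is negative for some self-affine sponges in $\R^3$. We show that in the plane it is always positive.

Let $\Phi=\{\varphi_i\}$ be a finite family of invertible affine contractions of $\R^2$, with linear parts $A_i$ and attractor $K$. A \emph{subsystem} is a finite family $\Psi$ of compositions of the $\varphi_i$. Its self-affine measure with equal weights is denoted by $\mu_\Psi$. An \emph{ergodic measure} on $K$ is the image of an ergodic shift-invariant measure under the coding map. The dimension of a measure is its lower Hausdorff dimension.

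\begin{theorem}[Planar self-affine sets]\label{thm:plane}
For every finite family of invertible affine contractions of $\R^2$,
$$
\dim_HK=\sup_{\Psi}\dim\mu_\Psi=\sup_{\mu\text{ ergodic}}\dim\mu.
$$
\end{theorem}

The proof produces the subsystems together with lower bounds for their dimension, which involve only counts of words and contraction ratios.

The conclusion was known for self-similar sets with arbitrary overlaps, see Feng and Hu \cite{FH}. It was known for carpets whose rows either coincide or do not overlap, see \cite{Be,Mc}, Gatzouras and Lalley \cite{GL} and Bara\'nski \cite{Ba}. Overlapping rows were treated under additional separation conditions in \cite{FH} and by Fraser and Shmerkin \cite{FS}. A second group of results gives conditions under which the root of the pressure is attained. These include the theorems of B\'ar\'any, Hochman and Rapaport \cite{BHR}, Morris and Shmerkin \cite{MS} and Hochman and Rapaport \cite{HR} for irreducible systems, and of Rapaport \cite{Ra} for diagonal systems without exact overlaps on the axes. They have been extended to higher dimensions by Li, Pan and Zhang \cite{LPZ}, and to non-integrable surface repellers by Li, Pan, Tong and Xu \cite{LPTX}. To our knowledge, Theorem~\ref{thm:plane} is new even for diagonal systems with disjoint cylinders.

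We turn to Barnsley's problem. A \emph{box} is a product of bounded intervals. Let $d\ge1$, and let $\{I_i\}$ be finitely many disjoint open boxes whose closures have union $[0,1]^d$. For $(x,y)\in\R^d\times\R$ let
\begin{equation}\label{eq:F}
\tF_i(x,y)=(\gamma_iU_ix+v_i,\ \lambda_iy+b_i\cdot x+t_i),\qquad 0<\gamma_i<|\lambda_i|<1,
\end{equation}
where $U_i$ is a signed permutation matrix. On $I_i\times\R$ put $F=\tF_i^{-1}$. Let $f$ be the first component of $F$, and assume that $f(I_i)\subseteq[0,1]^d$. The set $\mathfrak S_\infty$ where some iterate of $f$ is undefined lies in countably many hyperplanes. For $x\notin\mathfrak S_\infty$ there is a unique $G(x)$ for which the orbit of $(x,G(x))$ is bounded, and $G$ is continuous at $x$. The \emph{repeller} $\Lambda$ is the closure of the graph of $G$. For $d=2$ it represents a monochrome picture. The inequality $\gamma_i<|\lambda_i|$ is the standing assumption of \cite{BRS}, written for the local inverses.

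For a word $w=w_0\dots w_{n-1}$ let $I_w=\bigcap_{k<n}f^{-k}I_{w_k}$ and $\tF_w=\tF_{w_0}\circ\dots\circ\tF_{w_{n-1}}$. A \emph{return system} is a set $\Psi$ of $N\geq1$ words of the same length $n$ such that
\begin{enumerate}[(i)]
\item for some nonempty open box $B$, we have $f^n(B\cap I_w)\supseteq B$ for all $w\in\Psi$;
\item $\tF_w(x,y)=(\gamma x+v_w,\lambda y+b_w\cdot x+t_w)$, with $0<\gamma<\lambda<1$ independent of $w\in\Psi$.
\end{enumerate}
Let $\cA(\Psi)$ be the affine hull of the slopes $b_w/(\gamma-\lambda)$, and fix a box $O\supseteq\Lambda$. For $L\in\R^d$ put $\ell_L(x,y)=y-L\cdot x$. Let $M_L$ be the largest number of words $w\in\Psi$ for which $\tF_w(O)$ meets one level set of $\ell_L$, and let $M=\min_{L\in\cA(\Psi)}M_L$. With $\chi_1=\log(1/\lambda)$ and $\chi_2=\log(1/\gamma)$, define
\begin{equation}\label{eq:D}
\cD(\Psi)=\frac{\log N}{\chi_2}+\Big(1-\frac{\chi_1}{\chi_2}\Big)\min\Big\{1,\frac{\log(N/M)}{\chi_1}\Big\}.
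\end{equation}
For a carpet with $N/M$ rows of $M$ rectangles each, this is McMullen's formula.

\begin{theorem}[Repellers, arbitrary base]\label{thm:rep}
For every system \eqref{eq:F},
$$
\dim_H\Lambda=\max\Big\{d,\ \sup_\Psi\cD(\Psi)\Big\}=\sup_\mu\dim\mu,
$$
where $\Psi$ runs over the return systems and $\mu$ over the ergodic $F$-invariant probability measures on $\Lambda$.
\end{theorem}

In \cite{BRS} the base is Markov unless $d=1$, and either an exponential separation condition or a non-diagonality condition is imposed. None of these is needed here, and neither is transitivity. Fractal interpolation surfaces have recently been studied by Ma\l ysz \cite{Ma}. We do not treat fibres of dimension two or more, nor general rotations of the base, and we do not claim that the suprema in the two theorems are attained.

The main idea is a choice of scale. Take a Frostman measure on the set, and let $\beta$ be the lower dimension of its projection to the weakly contracted axis. Horizontal strips of height $\rho$ have mass at most about $\rho^\beta$ for \emph{all} $\rho$, and at least about $\rho^\beta$ for \emph{some} $\rho$. We use the first fact at the long side of a cylinder and the second at its short side. This yields a carpet-like subsystem with almost no loss of dimension. A related choice of scale occurs in the upper bounds of \cite{Mc} and of Kenyon and Peres \cite{KP}.

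The subsystem may be sheared, and its cylinders may cross. We handle this with two dichotomies, Propositions~\ref{prop:strong} and~\ref{prop:weak}, which belong to the line of entropy growth arguments started by Hochman \cite{Ho}. For $d=1$ and separated cylinders, the first is contained in \cite[Proposition~6.6]{BHR}, and the comparison of two nearby projections is also the basis of Wu \cite{Wu} and \cite{LPTX}. The second is modelled on the result of \cite{HR} that the long direction of the cylinders is a function of the point. Our proofs are direct and do not use an inverse theorem.

\subsection*{Organisation}
Section~\ref{sec:pre} collects the tools. The scale is chosen in Section~\ref{sec:scale}, and the two dichotomies are proved in Section~\ref{sec:hom}. Theorem~\ref{thm:plane} is proved in Section~\ref{sec:plane} and Theorem~\ref{thm:rep} in Section~\ref{sec:rep}. Section~\ref{sec:ex} contains applications to carpets and fractal interpolation functions.

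\section{Preliminaries}\label{sec:pre}

\subsection{Symbolic dynamics and entropy}
Let $\Psi=\{\psi_i\}_{i=1}^N$ be a family of invertible affine maps which are contractions in some norm. Let $\omega=(\omega_n)_{n\in\mathbb Z}$ be independent and uniformly distributed letters, let $\sigma$ be the left shift, and let $\cP$ be the $\sigma$-algebra generated by the past $(\omega_n)_{n<0}$. The point
$$
z=\lim_{n\to\infty}\psi_{\omega_0}\circ\dots\circ\psi_{\omega_n}(0)
$$
has law $\mu_\Psi$.

We write $H$ for Shannon entropy and $I$ for mutual information. Put $[X]_\rho=\rho\lfloor X/\rho\rfloor$, coordinatewise for vectors. The following facts are standard.
\begin{enumerate}[(E1)]
\item If $X$ is bounded and its conditional law given $\cG$ is almost surely exact dimensional with dimension $\delta$, then $H([X]_\rho\mid\cG)=(\delta+o(1))\log(1/\rho)$.
\item (Pinsker's inequality.) The expected total variation norm of the difference between the laws of $X$ given $\cG$ and given $(\cG,Y)$ is at most $\sqrt{2I(X;Y\mid\cG)}$.
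\item $|I(X;Y\mid\cG,Q)-I(X;Y\mid\cG,Q')|\le H(Q\mid Q')+H(Q'\mid Q)$.
\end{enumerate}

\subsection{The dimension of self-affine measures}
We use the Ledrappier--Young formula of B\'ar\'any and K\"aenm\"aki \cite{BK} and Feng \cite{Fe}, in the case of at most two distinct Lyapunov exponents $0<\chi_1\le\chi_2$. If $\chi_1<\chi_2$, let $V$ be the Oseledets subspace which is contracted at rate $\chi_2$. It is a function of the past. Let $Z$ be the image of $z$ in the quotient by $V$, and put
$$
h_1=H(\omega_0\mid Z,\cP),\qquad h_2=H(\omega_0\mid z).
$$

\begin{theorem}[\cite{BK,Fe}]\label{thm:LY}
The measure $\mu_\Psi$ is exact dimensional. If $\chi_1=\chi_2$, its dimension is $(\log N-h_2)/\chi_2$. Otherwise the law of $Z$ given $\cP$ is almost surely exact dimensional with dimension $\delta=(\log N-h_1)/\chi_1$, and $\dim\mu_\Psi=\delta+(h_1-h_2)/\chi_2$.
\end{theorem}

In particular, if $h_2=0$ then
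\begin{equation}\label{eq:LY}
\dim\mu_\Psi=\frac{\log N}{\chi_2}+\Big(1-\frac{\chi_1}{\chi_2}\Big)\delta,
\end{equation}
where the last term is absent when $\chi_1=\chi_2$.

A planar system is \emph{strongly irreducible} if its linear parts preserve no finite nonempty set of lines. It is \emph{exponentially separated} if, for some $c>0$ and every $n$, the compositions along distinct words of length $n$ are at distance at least $c^n$.

\begin{theorem}[{\cite[Theorem~1.1]{HR}}]\label{thm:HR}
Let $\Psi$ be a planar system which is strongly irreducible and exponentially separated, is not conformal in any basis, and has no common fixed point. Then
$$
\dim\mu_\Psi=\min\Big\{2,\ \frac{\log N}{\chi_1},\ 1+\frac{\log N-\chi_1}{\chi_2}\Big\}.
$$
\end{theorem}

\subsection{Piecewise expanding maps on boxes}
For the system \eqref{eq:F}, every nonempty $I_w$ is an open box. An iterate of $F$ is a system of the same form with the same repeller. Write $\gamma_w,\lambda_w,U_w,b_w$ for the coefficients of $\tF_w$. Summing a geometric series gives
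\begin{equation}\label{eq:bw}
|b_w|\le C|\lambda_w|.
\end{equation}
The next lemma follows the ideas of Hofbauer \cite{Hof} and Buzzi \cite{Bu}.

\begin{lemma}\label{lem:bdry}
Let $\tau>d-1$. After $F$ is replaced by a suitable iterate, every box $J$ satisfies
$$
\sum_{i:\,I_i\cap\partial J\ne\emptyset}\gamma_i^\tau\le\frac12.
$$
\end{lemma}

\begin{proof}
A point lies in the closure of at most $2^d$ disjoint open boxes. Hence for every $m$ there is $\eta>0$ such that a set of diameter at most $\eta$ meets at most $2^d$ of the boxes $I_u$ with $|u|=m$.

Let $S$ have diameter at most $\eta r$. If $\gamma_w\ge r$, then $f^{|w|}(S\cap I_w)$ has diameter at most $\eta$. So $S$ meets at most $C_m2^{dn/m}$ of the boxes $I_w$ with $|w|=n$ and $\gamma_w\ge r$. The set $\partial J\cap[0,1]^d$ is covered by $C_mr^{1-d}$ such sets $S$. Grouping the words according to the dyadic size of $\gamma_w$, we get
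$$
\sum_{|w|=n,\ I_w\cap\partial J\ne\emptyset}\gamma_w^\tau\le C_m\,n\,2^{dn/m}\big(\max_i\gamma_i\big)^{n(\tau-d+1)}.
$$
If $m$ is large, this tends to zero as $n\to\infty$.
\end{proof}

\section{The choice of the scale}\label{sec:scale}

\begin{lemma}\label{lem:scale}
Let $E\subset\R^d\times\R$ be a bounded Borel set with $\dim_HE>s>0$, and let $\eps>0$. There is $\beta\in[0,1]$ such that, for arbitrarily small $r>0$, some probability measure $\nu_r$ on $E$ has the following properties. For every interval $S$ with $|S|\ge r$, every $q\ge1$ and every $q$-Lipschitz map $\xi\colon S\to\R^d$,
\begin{align}
\nu_r(\R^d\times S)&\le r^{-\eps}|S|^\beta,\label{eq:slab}\\
\nu_r\{(x,y):y\in S,\ |x-\xi(y)|\le qr\}&\le q^d\,r^{s-\beta-\eps}|S|^\beta.\label{eq:tube}
\end{align}
\end{lemma}

\begin{proof}
By Frostman's lemma, there is a probability measure $\nu$ on $E$ with $\nu(B(z,\rho))\le C\rho^s$ for all $z$ and $\rho$. Let $\bar\nu$ be its projection to the $y$-axis, and let $\beta$ be the essential infimum of the lower local dimension of $\bar\nu$. Put $\eta=\eps/4$. There is a Borel set $Y$ with $\bar\nu(Y)>0$ such that every $y\in Y$ satisfies
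$$
\bar\nu(B(y,\rho))\le C\rho^{\beta-\eta}\quad\text{for all }\rho\le1,
$$
and also $\bar\nu(B(y,r))\ge r^{\beta+\eta}$ for infinitely many $r=2^{-k}$. Let $Y_r$ be the set of those $y\in Y$ for which the last inequality holds at $r$. By the Borel--Cantelli lemma, $\bar\nu(Y_r)\ge r^\eta$ for infinitely many $r$. For these $r$, let $\nu_r$ be the normalised restriction of $\nu$ to $\R^d\times Y_r$.

If $|S|\ge r$ and $S$ meets $Y$, then the $r$-neighbourhood of $S$ has $\bar\nu$-measure at most $Cr^{-\eta}|S|^\beta$. This gives \eqref{eq:slab} for small $r$. It also shows that $S\cap Y_r$ contains at most $Cr^{-\beta-2\eta}|S|^\beta$ points at mutual distances greater than $2r$. Hence $S\cap Y_r$ is covered by $Cr^{-\beta-2\eta}|S|^\beta$ intervals of length $r$. The part of the tube in \eqref{eq:tube} above one such interval is covered by $Cq^d$ balls of radius $r$, each of $\nu_r$-measure at most $Cr^{s-\eta}$. This proves \eqref{eq:tube}.
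\end{proof}

The next lemma converts these bounds into counts of words.

\begin{lemma}\label{lem:count}
Fix $C$ and $0<\eps<1$, and let $r$ be small. Let $\cW$ be a set of at most $r^{-C}$ elements, with weights $\nu_w\in[0,1]$ of total at least $r^\eps$. There is $\cW'\subseteq\cW$ of cardinality $N\ge r^{2\eps}/\max_w\nu_w$ such that every subset of $\cW'$ of total weight at most $P$ has at most $2r^{-2\eps}PN$ elements.
\end{lemma}

\begin{proof}
The weights below $r^{C+1}$ add up to at most $r$. The others fall into $O(\log(1/r))$ classes in which the weights differ by a factor of at most $2$. The heaviest class has total weight at least $r^{2\eps}$, and we take it as $\cW'$.
\end{proof}

We record the resulting estimate. Suppose that $0<\gamma<\lambda<1$, that $\log\gamma$ and $\log\lambda$ are comparable to $\log r$, and that
\begin{equation}\label{eq:NM}
N\ge r^{O(\eps)}\gamma^{\beta-s}\lambda^{-\beta},\qquad N/M\ge r^{O(\eps)}\lambda^{-\beta}.
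\end{equation}
Since $\beta\le1$, the right-hand side of \eqref{eq:D} is then at least
\begin{equation}\label{eq:value}
s-\beta+\beta\frac{\chi_1}{\chi_2}+\Big(1-\frac{\chi_1}{\chi_2}\Big)\beta-O(\eps)=s-O(\eps).
\end{equation}
Whenever Lemma~\ref{lem:scale} is used, the constants in $O(\eps)$ do not depend on $\eps$ or $r$.

\section{Homogeneous triangular systems}\label{sec:hom}

\subsection{A criterion for full entropy}
A probability measure on $\R$ is \emph{$c$-spread} if two independent samples differ by at least $c$ with probability at least $c$. Every measure other than a point mass is $c$-spread for some $c>0$. A $2c$-spread measure stays $c$-spread if it is changed by at most $c$ in total variation norm, or if each point is moved by at most $c/2$.

\begin{lemma}\label{lem:shift}
For all $c,\eta\in(0,1)$ and $R\ge2$ there is $\eps>0$ with the following property. Let $X,X',D$ be bounded real random variables and $\cG$ a $\sigma$-algebra such that
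\begin{enumerate}[(a)]
\item $|D|\le1/c$ and $|X'-X-D|\le\eps$;
\item $I(D;X\mid\cG)\le\eps$ and $I(D;X'\mid\cG)\le\eps$;
\item the law of $D$ given $\cG$ is $c$-spread with probability at least $1-\eta$.
\end{enumerate}
Then $H([X]_1\mid[X]_R,\cG)\ge(1-2\eta)\log R-C_c$, where $C_c$ depends only on $c$.
\end{lemma}

\begin{proof}
Let $\zeta$ be uniform on $[0,1]$ and independent of everything else. Let $p,p'$ be the densities of $X+\zeta$ and $X'+\zeta$ given $\cG$, and let $p_D,p_D'$ be their densities given $(\cG,D)$. By (b) and (E2), both $\E\|p_D-p\|_1$ and $\E\|p'_D-p'\|_1$ are at most $\sqrt{2\eps}$. By (a), $\|p_D'-p_D(\cdot-D)\|_1\le2\eps$. Hence $\E\|p'-p(\cdot-D)\|_1\le5\sqrt\eps$. If $\tilde D$ is a conditionally independent copy of $D$ given $\cG$, then
$$
\E\|p(\cdot-D)-p(\cdot-\tilde D)\|_1\le10\sqrt\eps.
$$
By (c) and Markov's inequality, with probability at least $1-2\eta$ there is $t\in[c,2/c]$ with $\|p-p(\cdot-t)\|_1\le10\sqrt\eps/(c\eta)$.

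On this event, $p$ is within $10R\sqrt\eps/(c\eta)$ of the average $\bar p$ of its translates by $jt$, $0\le j<\lfloor R\rfloor$. This average is a mixture of uniform measures on arithmetic progressions with step $t$ and $\lfloor R\rfloor$ terms. Such a progression has at most $1+1/c$ terms in a unit interval, and it meets at most $2+2/c$ cells of the grid of mesh $R$. By concavity, the entropy of $\bar p$ at mesh $1$, conditioned on mesh $R$, is at least $\log R-C_c$. For fixed $R$ this conditional entropy is uniformly continuous in total variation. So the same bound holds for $p$, with a larger $C_c$, if $\eps$ is small. Removing $\zeta$ changes the entropy by at most an absolute constant.
\end{proof}

\begin{lemma}\label{lem:01}
Let $\cH$ be a $\sigma$-algebra which, together with $\omega_0$, generates $\sigma^{-1}\cH$. Let $\xi$ be a real random variable such that $\xi-a\,\xi\circ\sigma$ is a function of $\omega_0$ for some $a\ne0$. Then either $\xi$ is $\cH$-measurable, or its law given $\cH$ is almost surely not a point mass.
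\end{lemma}

\begin{proof}
Let $\Omega_0$ be the event that this conditional law is a point mass. Almost everywhere on $\Omega_0$, the law of $\xi$ given $\cH$ and $\omega_0$ is a point mass too, and so is the law of $\xi\circ\sigma$ given $\sigma^{-1}\cH$. Thus $\Omega_0\subseteq\sigma^{-1}\Omega_0$ up to a null set, and ergodicity applies.
\end{proof}

\subsection{Invariant weak direction}
Consider the maps
\begin{equation}\label{eq:T1}
\psi_i(x,y)=(\gamma x+v_i,\ \lambda y+b_i\cdot x+t_i),\qquad 0<\gamma<\lambda<1,
\end{equation}
of $\R^d\times\R$. We have $\ell_L\circ\psi_i=\lambda\,\ell_{T_iL}+\text{const}$, where $T_iL=(\gamma L-b_i)/\lambda$. The fixed point of $T_i$ is $b_i/(\gamma-\lambda)$. Let $\cA$ be the affine hull of these fixed points. The Oseledets subspace $V$ is the kernel of $\ell_L$ for the random slope
$$
L=-\frac1\lambda\sum_{n\ge0}\Big(\frac\gamma\lambda\Big)^nb_{\omega_{-n-1}}\in\cA,
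$$
and we take $Z=\ell_L(z)$ in Theorem~\ref{thm:LY}.

\begin{proposition}\label{prop:strong}
For the system \eqref{eq:T1}, either $\delta=1$, or $\ell_{L_0}(z)$ is a measurable function of $Z$ and the past for every $L_0\in\cA$.
\end{proposition}

\begin{proof}
Write $z=(x,y)$, and let $\cH$ be generated by $\cP$ and $Z$. We have $\ell_{L_0}(z)=Z+(L-L_0)\cdot x$, and $L-L_0$ lies in the span of the vectors $b_i-b_{i'}$. So if the second alternative fails, then $\xi=(b_i-b_{i'})\cdot x$ is not $\cH$-measurable for some $i,i'$. Since $Z-\lambda Z\circ\sigma$ is a function of $\omega_0$ and the past, Lemma~\ref{lem:01} applies. The law of $\xi$ given $\cH$ is therefore almost surely not a point mass.

Let $\rho=(\gamma/\lambda)^n$. Change the past as follows: find the least $k\ge n$ with $\omega_{-k-1}\in\{i,i'\}$, and exchange $i$ and $i'$ at this position. This is a measure-preserving involution. It turns $Z$ into
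$$
Z'=Z+\rho\kappa\xi,\qquad\kappa=\pm\lambda^{-1}(\gamma/\lambda)^{k-n}.
$$
Here $\kappa$ is $\cP$-measurable, bounded and nonzero, and its law does not depend on $n$.

Fix $\eta>0$. Choose $c_1\in(0,1)$ such that, with probability at least $1-\eta/2$, the law of $\xi$ given $\cH$ is $4c_1$-spread and $|\kappa|\ge c_1$. This can be done independently of $n$. Take $c\le c_1^2$ with $|\kappa|(|\xi|+1)\le1/c$. Let $R$ be a large power of $\lambda/\gamma$, and let $\eps$ be at most the number given by Lemma~\ref{lem:shift}.

Let $W=(\omega_0,\dots,\omega_{j-1})$. For large $j$ there is a function $\xi_j$ of $W$ which is uniformly so close to $\xi$ that
$$
X=Z/\rho,\qquad X'=Z'/\rho,\qquad D=\kappa\xi_j
$$
satisfy (a). By martingale convergence, there is a finite partition of the line into intervals, whose endpoints are not atoms of the law of $Z$, such that the cell $Q$ of $Z$ satisfies $I(W;Z\mid\cP,Q)<\eps/2$. Let $\cG$ be generated by $\cP$ and $Q$.

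If $Q'$ is the cell of $Z'$, then also $I(W;Z'\mid\cP,Q')<\eps/2$, because the involution preserves the measure. Since $\Prob(Q\ne Q')\to0$ as $n\to\infty$, (E3) gives (b) for all large $n$. By (E2), the laws of $W$ given $\cG$ and given $\cH$ differ by at most $\sqrt\eps$ on average. This gives (c) if $\eps$ is small.

Lemma~\ref{lem:shift} now shows that, for all large $n$,
$$
H([Z]_\rho\mid\cP)-H([Z]_{R\rho}\mid\cP)\ge(1-2\eta)\log R-C_c-\log2.
$$
Summing along the scales $\rho=R^{-m}$ and using (E1), we get
$$
\delta\ge1-2\eta-(C_c+\log2)/\log R.
$$
Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Invariant strong direction}
Now consider the maps
\begin{equation}\label{eq:T2}
\psi_i(x,y)=(\gamma x+b_iy+v_i,\ \lambda y+t_i),\qquad0<\gamma<\lambda<1,
\end{equation}
of $\R^2$. Here $V$ is horizontal, and $\delta$ is the dimension of the law of $y$, where $z=(x,y)$. Put
$$
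\theta=\frac1\lambda\sum_{n\ge0}\Big(\frac\gamma\lambda\Big)^nb_{\omega_n}.
$$
This is the direction of the long sides of the cylinders. Indeed, if the code of $z'=(x',y')$ has the same first $n$ letters as that of $z$, then
\begin{equation}\label{eq:line}
x'-x=\theta\,(y'-y)+O(\gamma^n).
\end{equation}

\begin{proposition}\label{prop:weak}
Suppose that the $t_i$ in \eqref{eq:T2} are not all equal. Then either $\theta$ is a measurable function of $z$, or $\dim\mu_\Psi\ge1+\delta$.
\end{proposition}

\begin{proof}
Suppose that $\theta$ is not a function of $z$. By Lemma~\ref{lem:01}, applied to the $\sigma$-algebra generated by $\cP$ and $z$, the law of $\theta$ given $z$ is almost surely not a point mass.

Let $T=(\omega_0,\dots,\omega_{n-1})$, and let $\mathcal S_n$ be the set of powers of two in the interval $[(\gamma^2\lambda)^{n/3},(\gamma\lambda^2)^{n/3}]$. Its cardinality is comparable to $n$. For $\rho\in\mathcal S_n$, let $z'=(x',y')$ be a conditionally independent copy of $z$ given $(T,[y]_\rho)$. Then $(T,z,z')$ and $(T,z',z)$ have the same law, $|y'-y|\le\rho$, and \eqref{eq:line} holds.

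\emph{Step 1: $\Prob(|y'-y|<c\rho)\to0$ as $c\to0$, uniformly in $n$ and $\rho$.}
The law of $y$ is a self-similar measure which is not a point mass, so it has no atoms. The law $\nu_T$ of $y$ given $T$ is an average of copies of it, scaled by a factor in $(\lambda\rho,\rho]$. Hence, for every $u\in\R$,
$$
\nu_T(B(u,c\rho))\le\eta(c)\,\nu_T(B(u,C\rho)),
$$
where $\eta(c)\to0$ as $c\to0$. So $\Prob(|y'-y|<c\rho\mid T)$ is at most $\eta(c)$ times the sum of the $\nu_T$-measures of the $C\rho$-neighbourhoods of the cells of mesh $\rho$. This sum is bounded.

\emph{Step 2: the fine digits of $y$ are almost independent of $T$.}
By (E1) and self-similarity, uniformly for $\gamma^n\le\rho\le\lambda^n$,
\begin{equation}\label{eq:condent}
H([y]_\rho\mid T)=\delta\log(\lambda^n/\rho)+o(n),\qquad I(T;[y]_\rho)=\delta n\chi_1+o(n).
\end{equation}
Fix $l$, and put $Y=[y]_{2^{-l}\rho}$ and $Y'=[y']_{2^{-l}\rho}$. The numbers $I(T;Y\mid[y]_\rho)=I(T;Y)-I(T;[y]_\rho)$ are nonnegative, and by \eqref{eq:condent} their sum over $\rho\in\mathcal S_n$ is $o(n)$. Moreover, $Y'$ is independent of $z$ given $(T,[y]_\rho)$. Therefore
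$$
I(T;Y'\mid z)\le H(Y'\mid[y]_\rho)-H(Y'\mid T,[y]_\rho)=I(T;Y\mid[y]_\rho).
$$
So, for fixed $l$ and $\eps>0$, all but $o(n)$ of the scales $\rho\in\mathcal S_n$ satisfy
\begin{equation}\label{eq:good}
I(T;Y'\mid z)<\e_0,\qquad\text{where }\e_0=\eps/3.
\end{equation}

\emph{Step 3: the entropy of $x$ given $y$.}
Fix $\eta>0$. Choose $c_1\in(0,1)$ such that, with probability at least $1-\eta/2$, the law of $\theta$ given $z$ is $4c_1$-spread and $|y'-y|\ge2c_1\rho$. Take $c\le c_1^2$ with $|\theta|+1\le1/c$. Let $R$ be a large power of two, and let $\eps$ be at most the number given by Lemma~\ref{lem:shift}.

Let $W=(\omega_0,\dots,\omega_{j-1})$, and let $\theta_j$ be the corresponding partial sum of $\theta$. Choose $j$ and $l$ so large that, by \eqref{eq:line},
$$
X=x/\rho,\qquad X'=x'/\rho,\qquad D=\theta_j\,(Y'-Y)/\rho
$$
satisfy (a) for all large $n$. Take a finite partition into squares with $\mu_\Psi$-null boundaries such that the cell $Q$ of $z$ satisfies $I(W;z\mid Q)<\eps/3$. Let $Q'$ be the cell of $z'$, and let $\cG$ be generated by $Q$, $Y$ and $Y'$.

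At a scale satisfying \eqref{eq:good} we have $I(W;z,Y'\mid Q)<2\eps/3$, and by symmetry $I(W;z',Y\mid Q')<2\eps/3$. Since $\Prob(Q\ne Q')\to0$, (E3) and the chain rule give (b) for large $n$. By (E2), the laws of $W$ given $\cG$ and given $z$ are both within $O(\sqrt\eps)$ of its law given $Q$, on average. This gives (c) if $\eps$ is small. As $[y]_\rho$ is $\cG$-measurable, Lemma~\ref{lem:shift} yields
\begin{equation}\label{eq:xent}
H([x]_\rho\mid[x]_{R\rho},[y]_\rho)\ge(1-2\eta)\log R-C_c
\end{equation}
for all but $o(n)$ of the scales $\rho\in\mathcal S_n$.

\emph{Step 4: summation.}
By \eqref{eq:line}, given $T$ and $[y]_{R\rho}$, the variable $[x]_{R\rho}$ takes a number of values which is bounded independently of $R$. Hence
$$
H([z]_\rho\mid[z]_{R\rho})\ge H([y]_\rho\mid[y]_{R\rho},T)-C+H([x]_\rho\mid[x]_{R\rho},[y]_\rho).
$$
Average over $\rho\in\mathcal S_n$ and let $n\to\infty$. By (E1), \eqref{eq:condent} and \eqref{eq:xent},
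$$
\dim\mu_\Psi\cdot\log R\ge(\delta+1-2\eta)\log R-C-C_c.
$$
Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Planar self-affine sets}\label{sec:plane}

In this section we prove Theorem~\ref{thm:plane}. Let $s^*=\sup_\Psi\dim\mu_\Psi$. For a subsystem $\Psi$, the suitably averaged shifts of a random concatenation of its words form an ergodic measure. The projection of this measure is a finite convex combination of affine images of $\mu_\Psi$, so it has the same dimension. Thus it is enough to fix $0<s<\dim_HK$ and to show that $s^*\ge s$.

Give each point of $K$ its lexicographically first code. Write $\varphi_w$ and $A_w$ for the compositions along a word $w$, and $\alpha_1\ge\alpha_2$ for the singular values of $A_w$. An \emph{$s$-Frostman measure} is a probability measure with $\nu(B(z,\rho))\le C\rho^s$ for all $z$ and $\rho$. It satisfies
\begin{equation}\label{eq:rect}
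\nu(\text{an }\alpha_1\times\alpha_2\text{ rectangle})\le C\min\{\alpha_1^s,\ \alpha_1\alpha_2^{s-1}\}.
\end{equation}

\subsection{Round cylinders}\label{sec:round}
Suppose that for arbitrarily small $r$ there are
\begin{itemize}
\item a probability measure on $K$ which gives mass at most $r^{s-O(\eps)}$ to every ball of radius $r$;
\item a set of words of equal length, with singular values in $[r^{1+\eps},r^{1-\eps}]$, whose cylinders $\varphi_w(K)$ cover a set of mass at least $r^\eps$.
\end{itemize}
A maximal disjoint family of these cylinders has $N\ge r^{-s+O(\eps)}$ members. For the resulting subsystem $h_2=0$, so \eqref{eq:LY} gives $s^*\ge\log N/\chi_2\ge s-O(\eps)$.

In particular, $s^*\ge s$ if for infinitely many $n$ the cylinders of length $n$ with $\alpha_1\le n^C\alpha_2$ cover a set of $s$-Frostman measure at least $n^{-C}$. To see this, sort the words by the dyadic size of $\alpha_2$. This settles the case when the $A_i$ are conformal in some basis. It also settles the case when $K$ lies on a line, since the maps can then be replaced by similitudes with the same action on $K$.

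\subsection{The strongly irreducible case}
Suppose that $\Phi$ is strongly irreducible and not conformal in any basis. We extract a subsystem to which Theorem~\ref{thm:HR} applies. Similar reductions appear in \cite{MS,BHR}.

As is well known, some $A_p$ has real eigenvalues of distinct moduli. Let $u^+$ and $u^-$ be its attracting and repelling lines. By strong irreducibility, every line has infinitely many images and infinitely many preimages under the $A_w$. Choose words $a_0',a_1',a_2'$ such that the lines $A_{a_i'}^{-1}u^-$ are distinct and differ from $u^+$. Let $\cC$ be a closed arc of lines around $u^+$ which avoids them. Choose words $a_0,a_1,a_2$ such that the lines $A_{a_i}u^+$ are distinct and interior to $\cC$; this is arranged by prefixing a power of $p$. For large $k$, the words $e_i=a_ip^ka_i'$ map $\cC$ onto three disjoint arcs in its interior. Their repelling lines are distinct and lie outside $\cC$. So the pair $e_1,e_2$ is already strongly irreducible and non-conformal.

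There are $\eta>0$, $l$ and $C_0$ with the following property. If $w$ has $\alpha_1\ge C_0\alpha_2$, then for some $g'\in\{e_1,e_2\}$ the arc $A_{g'}\cC$ makes an angle of at least $\eta$ with the direction most contracted by $A_w$. Consequently $A_wA_{g'}\cC$ lies within $O(\alpha_2/\alpha_1)$ of the major axis of the ellipse $A_w(B(0,1))$. This axis is far from one of the repelling lines of $e_1,e_2$, so $A_{gwg'}\cC\subseteq\cC$ for some $g\in\{e_1^l,e_2^l\}$.

Let $\nu$ be an $s$-Frostman measure on $K$. By Section~\ref{sec:round}, we may assume that for every large $n$ there is a set $\cW$ of words of length $n$ with $\alpha_1\ge C_0\alpha_2$, whose cylinders cover a set of measure at least $n^{-C}$. By pigeonholing, they have the same $g$ and $g'$, and the same $\alpha_1$ and $\alpha_2$ up to a factor of $2$.

Call $w,w'\in\cW$ \emph{adjacent} if $\varphi_w(K)$ meets $\varphi_{w'}(K)$ and $A_{wg'}\cC$ meets $A_{w'g'}\cC$. The cylinders adjacent to a given one lie in a single $C\alpha_1\times C\alpha_2$ rectangle. By \eqref{eq:rect}, a maximal set $\cW'$ of pairwise non-adjacent words satisfies
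\begin{equation}\label{eq:Nlyap}
\#\cW'\ge n^{-C}\max\{\alpha_1^{-s},\ \alpha_1^{-1}\alpha_2^{1-s}\}.
\end{equation}

Let $\Psi$ consist of $e_1$, $e_2$ and the words $e_0gwg'$ with $w\in\cW'$. Its maps act on points and lines, and they send $K\times\cC$ to pairwise disjoint subsets of itself. Their inverses are Lipschitz, so $\Psi$ is exponentially separated.

There is no common fixed point. Otherwise all the cylinders of $\cW'$ would share a point, and those of $\cW$ would lie in a ball of measure at most $C\alpha_1^s<n^{-C}$.

Each $A_{e_0gwg'}$ has norm $O(\alpha_1)$ and multiplies the lengths of vectors in $\cC$ by at least a constant times $\alpha_1$. Its determinant is comparable to $\alpha_1\alpha_2$. The words $e_1,e_2$ have exponentially small weight. Hence $\chi_i=\log(1/\alpha_i)+O(1)$ for $i=1,2$. Theorem~\ref{thm:HR} and \eqref{eq:Nlyap} give $\dim\mu_\Psi\ge s-o(1)$.

\subsection{The reducible case}
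Matrices which preserve a finite set of at least three lines are conformal in some basis. So we may now assume that $K$ does not lie on a line and that, in suitable coordinates, one of the following holds.
\begin{itemize}
\item[(M)] Every $A_i$ is diagonal or antidiagonal.
\item[(T)] Every $A_i$ is upper triangular, and the horizontal axis is the only common eigenline.
\end{itemize}
In case (T), write $A_w=\left(\begin{smallmatrix}p_w&b_w\\0&q_w\end{smallmatrix}\right)$. In case (M), let $p_w$ and $q_w$ be the nonzero entries of the first and second rows, and put $b_w=0$.

The \emph{type} of $w$ consists of its length, $p_w$, $q_w$ and, in case (M), whether $A_w$ is diagonal. The words of length at most $n$ have at most $n^C$ types. The sign patterns of the words form a finite group. So for each type there is a suffix, from a fixed finite list, which makes the matrix upper triangular with positive diagonal. We call it the \emph{correcting suffix}.

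For a point of $K$ let $w$ be the first $n$ letters of its code, and put $g_n=|p_w/q_w|$. In case (T) we have $b_{wi}/q_{wi}=b_w/q_w+(p_w/q_w)\,b_i/q_i$. Hence in both cases
\begin{equation}\label{eq:shear}
|b_w|\le Cn|q_w|\max_{k\le n}g_k.
\end{equation}
By countable stability, there is a Borel set $E\subseteq K$ with $\dim_HE>s$ on which one of the following holds, for some constant $C_1$:
\begin{enumerate}
\item $\sup_ng_n\le C_1$;
\item we are in case (T), and $\sup_ng_n=\infty$;
\item we are in case (M), and $\inf_ng_n\ge1/C_1$;
\item we are in case (M), $\sup_ng_n=\infty$ and $\inf_ng_n=0$.
\end{enumerate}
Case (3) becomes case (1) when the axes are exchanged. In case (4), the ratios $g_{n+1}/g_n$ are bounded away from $0$ and $\infty$, so $g_n$ returns infinitely often to a fixed compact subset of $(0,\infty)$. The Borel--Cantelli lemma and Section~\ref{sec:round} then give $s^*\ge s$.

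\subsubsection*{Case (1)}
Apply Lemma~\ref{lem:scale} to $E$. To each point of $E$ assign the shortest prefix $w$ of its code with $|p_w|\le r$. The weight of a word is the $\nu_r$-measure of the points assigned to it. The lengths of these words are comparable to $\log(1/r)$. So one type has total weight at least $r^\eps$. Let $\cW$ be the assigned words of this type, let $n$ be their length, and put $p=|p_w|$ and $q=|q_w|$. Then $p$ is comparable to $r$, and $|b_w|\le Cnq$ by \eqref{eq:shear}.

If $q/p$ is bounded along a sequence of scales $r$, then \eqref{eq:tube} with $|S|=2r$ and Section~\ref{sec:round} give $s^*\ge s-O(\eps)$. So assume that $q/p$ is large.

Let $C_2$ be a large constant. Call $w,w'\in\cW$ \emph{adjacent} if their cylinders meet and $|b_w-b_{w'}|\le C_2np$. The cylinders adjacent to a given one lie in a tube of height $Cq$, width $Cnr$ and slope at most $Cn$. Choose a maximal set of pairwise non-adjacent words, and transfer the weight of every other word to an adjacent chosen one. By \eqref{eq:tube}, each new weight is at most $r^{s-\beta-2\eps}q^\beta$. By \eqref{eq:slab}, the chosen words whose cylinders meet a given horizontal line have total weight at most $Cr^{-\eps}q^\beta$. Lemma~\ref{lem:count} gives a set $\cW'$ of $N$ non-adjacent words, at most $M$ of whose cylinders meet any horizontal line, with
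\begin{equation}\label{eq:NMpq}
N\ge r^{O(\eps)}p^{\beta-s}q^{-\beta},\qquad N/M\ge r^{O(\eps)}q^{-\beta}.
\end{equation}
In particular, $N$ is large.

We now append suffixes. In case (M), append the correcting suffix to every word of $\cW'$. In case (T), two of the maps induced on the $y$-axis do not commute, because $K$ is not contained in a horizontal line. Say that these are the $i$th and $j$th maps. Append $ij$ and then the correcting suffix. If all the resulting maps have the same vertical translation, use $ji$ in place of $ij$ for one word.

We obtain a subsystem $\Psi$ of the form \eqref{eq:T2}. Here $\gamma$ is comparable to $p$, $\lambda$ is comparable to $q$, and $\gamma<\lambda/2$. In case (T), its vertical translations are not all equal. We have $|\theta|\le Cn$, and if $\omega_0$ comes from the word $w$, then
$$
|\theta-b_w/q_w|\le Cnp/q.
$$
The constant here does not depend on $C_2$. So, if $C_2$ is large, the pair $(z,\theta)$ determines $\omega_0$.

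The coordinate $y$ leaves at most $M$ possibilities for $\omega_0$. Hence $h_1\le\log M$ and $\delta\ge\log(N/M)/\chi_1$. By Proposition~\ref{prop:weak}, there are two alternatives; in case (M) the first one holds because $\theta=0$.

If $\theta$ is a function of $z$, then $h_2=0$. By \eqref{eq:NMpq}, the estimates \eqref{eq:NM} hold, so \eqref{eq:LY} and \eqref{eq:value} give $\dim\mu_\Psi\ge s-O(\eps)$.

Otherwise $\dim\mu_\Psi\ge1+\delta\ge1+\beta-O(\eps)$. The set $K$ is covered by $C/r$ vertical tubes of width $r$ and bounded height. So \eqref{eq:tube} forces $s\le1+\beta+\eps$, and again $\dim\mu_\Psi\ge s-O(\eps)$.

\subsubsection*{Case (2)}
Let $\nu$ be an $s$-Frostman measure on $E$. Every point of $E$ has infinitely many times $n$ with $g_n=\max_{k\le n}g_k$. At such a time $|b_w|\le Cn|p_w|$, by \eqref{eq:shear}. By the Borel--Cantelli lemma, for infinitely many $n$ there is a set of such words, of length $n$ and of one type, whose cylinders cover a set of measure at least $n^{-C}$. Put $p=|p_w|\ge q=|q_w|$. By Section~\ref{sec:round}, we may assume that $p/q$ is large.

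Each cylinder lies in an axis-parallel $Cnp\times Cq$ rectangle. By \eqref{eq:rect}, a maximal disjoint family of them has
$$
N\ge n^{-C}\max\{p^{-s},\ p^{-1}q^{1-s}\}
$$
members. Some $A_i$ has distinct eigenvalues, and there is only one common eigenline. So two of the matrices, say $A_i$ and $A_j$, do not commute. Append $ij$ and the correcting suffix to the words of the family. If all the off-diagonal entries are then equal, use $ji$ for one word.

After the axes are exchanged, we have a subsystem $\Psi$ of the form \eqref{eq:T1} with $d=1$. It has disjoint cylinders, and $\cA=\R$. Moreover $\chi_1=\log(1/p)+O(1)$ and $\chi_2=\log(1/q)+O(1)$. By Proposition~\ref{prop:strong}, either $\delta=1$, or $z$ is a function of $Z$ and the past, so that $h_1=0$. Accordingly, $\dim\mu_\Psi$ equals $1+(\log N-\chi_1)/\chi_2$ or $\log N/\chi_1$. Both numbers are at least $s-o(1)$.

This completes the proof of Theorem~\ref{thm:plane}. \qed

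\section{The repeller with a general base}\label{sec:rep}

In this section we prove Theorem~\ref{thm:rep}.

\subsection{Lower bound}
Let $\Psi$ be a return system, and identify it with the family $\{\tF_w\}_{w\in\Psi}$. Every concatenation $w$ of its words has $I_w\ne\emptyset$, so $\mu_\Psi$ is supported on $\Lambda$. A point of the base lies in the closure of at most $2^d$ boxes $I_w$ of a given length. Hence $nh_2=H(\omega_0,\dots,\omega_{n-1}\mid z)\le d\log2$ for all $n$, and $h_2=0$.

By Proposition~\ref{prop:strong}, either $\delta=1$, or $h_1\le H(\omega_0\mid\ell_L(z))\le\log M_L$ for every $L\in\cA(\Psi)$. In both cases \eqref{eq:LY} gives
$$
\dim_H\Lambda\ge\dim\mu_\Psi\ge\cD(\Psi).
$$

If $\dim\mu_\Psi>d$, then $\mu_\Psi(\mathfrak S_\infty\times\R)=0$. In this case $\mu_\Psi$ is invariant and ergodic for an iterate of $F$. Averaging its images gives an ergodic $F$-invariant measure of the same dimension.

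By Tsujii \cite{Ts}, every expanding piecewise linear map with polyhedral pieces has an ergodic absolutely continuous invariant probability measure. The lift of such a measure for $f$ to the graph of $G$ has dimension at least $d$.

It remains to show that $\sup_\Psi\cD(\Psi)\ge s$ whenever $d<s<\dim_H\Lambda$.

\subsection{Reduction to one box}
Fix $d-1<\tau<s-1$, and pass to the iterate given by Lemma~\ref{lem:bdry}. Return systems of the iterate are return systems of $F$.

For a word $w$ put $J_w=f^{|w|}(I_w)$. For the empty word this is the open unit cube. A position $k$ in an itinerary $w_0w_1\dots$ is \emph{full} if $I_{w_k}\subseteq J_{w_0\dots w_{k-1}}$. If $I_j\subseteq J_w$ and $w'$ starts with $j$, then $J_{ww'}=J_{w'}$. So after a full position, the fullness of later positions does not depend on the earlier letters.

If position $k$ is not full, then $I_{w_k}$ meets the boundary of the box $J_{w_0\dots w_{k-1}}$. Lemma~\ref{lem:bdry} therefore gives, for every word $w$ and every $l$,
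\begin{equation}\label{eq:nonfull}
\sum_v\gamma_v^\tau\le2^{-l},
\end{equation}
where $v$ runs over the continuations of $w$ of length $l$ which contain no full position. Thus the points of the base with finitely many full positions form a set of dimension at most $\tau$. The part of $\Lambda$ above this set and above $\mathfrak S_\infty$ has dimension less than $s$.

For a letter $i_0$, let $E$ be the set of points of the graph whose itinerary starts with $i_0$ and has this letter at infinitely many full positions. The rest of $\Lambda$ is covered by countably many affine images of such sets. So we can choose $i_0$ with $\dim_HE>s$.

A \emph{loop} is a word $w$ which starts with $i_0$ and has $I_{i_0}\subseteq J_w$. Concatenations of loops are loops, and loops satisfy condition (i) for return systems with $B=I_{i_0}$. A loop is \emph{straight} if $U_w$ is the identity and $\lambda_w>0$. The pairs $(U_w,\operatorname{sign}\lambda_w)$ of the loops form a finite group. Consider a nonempty prefix of the itinerary of a point of $E$ which is followed by a full position with letter $j$. It can be completed to a straight loop by a suffix from a fixed finite list. The suffix depends only on $j$, $U_w$ and the sign of $\lambda_w$.

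For a straight loop $w$, the map $T_wL=(\gamma_wL-b_w)/\lambda_w$ is a homothety with ratio $\kappa_w=\gamma_w/\lambda_w<1$ and centre $L_w=b_w/(\gamma_w-\lambda_w)$. Let $\cA$ be the affine hull of all these centres. Choose finitely many straight loops whose centres span $\cA$, and let $\mathcal U$ be the set of their concatenations in all possible orders. The words of $\mathcal U$ have the same length and the same ratios. Since
$$
T_vT_{v'}-T_{v'}T_v=(1-\kappa_v)(1-\kappa_{v'})(L_v-L_{v'}),
$$
the constant vectors $T_u-T_{u'}$, with $u,u'\in\mathcal U$, span $\cA-\cA$. As $T_{wu}=T_uT_w$, it follows that
\begin{equation}\label{eq:span}
\{L_{wu}:u\in\mathcal U\}\text{ spans }\cA\text{ for every straight loop }w.
\end{equation}

\subsection{Upper bound}
Fix $L\in\cA$, and apply Lemma~\ref{lem:scale} to $E$ in the coordinates $(x,\ell_L(x,y))$. For a point of $E$, take the shortest prefix of its itinerary whose base ratio is at most $r$. Write this prefix as $wjv$, where $j$ is the letter at its last full position, and assign the word $w$ to the point.

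There are at most $(\log(1/r))^C$ possibilities for $(|w|,\gamma_w,\lambda_w,U_w,j)$. So one of them occurs on a set of $\nu_r$-measure at least $r^\eps$. Let $\cW$ be the corresponding words $w$, weighted by the measure of the points of this set assigned to them. Put $\gamma=\gamma_w$ and $\lambda=|\lambda_w|$, so that $\lambda\ge\gamma\ge r$.

By \eqref{eq:nonfull}, each $w$ occurs with at most $C(\gamma/r)^\tau$ words $v$. By \eqref{eq:bw}, each set $\tF_{wjv}(\Lambda)$ lies in a vertical tube of width $Cr$ and height $C\lambda$. So \eqref{eq:tube} bounds the weight of $w$ by
\begin{equation}\label{eq:weight}
C(\gamma/r)^\tau r^{s-\beta-\eps}\lambda^\beta\le Cr^{-\eps}\gamma^{s-\beta}\lambda^\beta(r/\gamma)^a,\qquad a=s-1-\tau>0.
\end{equation}
Since $\#\cW\le\gamma^{-C}$, this gives $r^{2\eps}\le C\gamma^{-C}(r/\gamma)^a$. Hence, for $\eps<a/4$, we have $\gamma\le r^c$ with $c>0$ independent of $\eps$ and $r$. In particular the words of $\cW$ are nonempty, and $\log\gamma$ and $\log\lambda$ are comparable to $\log r$.

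Let $u_0$ be the suffix which completes the words of $\cW$ to straight loops. By \eqref{eq:bw}, for $u\in\mathcal U$ the values of $\ell_L$ on $\tF_{wu_0u}(O)$ are within $C\lambda$ of its values at the points assigned to $w$. By \eqref{eq:slab}, the words $w$ for which one of these sets meets a given level set of $\ell_L$ have total weight at most $Cr^{-\eps}\lambda^\beta$.

Take $\cW'\subseteq\cW$ from Lemma~\ref{lem:count}, and put
$$
\Psi=\{wu_0u:\ w\in\cW',\ u\in\mathcal U\}.
$$
This is a return system, with ratios comparable to $\gamma$ and $\lambda$. By \eqref{eq:span} we have $L\in\cA(\Psi)$, so $M\le M_L$. Lemma~\ref{lem:count} and \eqref{eq:weight} give \eqref{eq:NM}, and \eqref{eq:value} gives $\cD(\Psi)\ge s-O(\eps)$. This completes the proof of Theorem~\ref{thm:rep}. \qed

\section{Examples: Carpets and fractal functions}\label{sec:ex}

For a finite family $\{g_i\}$ of contracting similitudes of the line with equal weights, let
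$$
h_{RW}=\lim_{n\to\infty}\frac1nH(g_{\omega_0}\circ\dots\circ g_{\omega_{n-1}}).
$$
According to the recent preprints \cite{OA,KK}, the corresponding self-similar measure has dimension $\min\{1,h_{RW}/\chi\}$, where $\chi$ is its Lyapunov exponent. We have not used this result so far. Combined with our theorems, it gives formulas which involve only the contraction ratios and the exact coincidences among the maps.

For a diagonal system $\Psi$ of $N$ maps with exponents $\chi_1\le\chi_2$, let $h_{RW}(\Psi)$ be the above entropy of the maps induced on an axis with exponent $\chi_1$. Put
$$
\cD_{RW}(\Psi)=\frac{\log N}{\chi_2}+\Big(1-\frac{\chi_1}{\chi_2}\Big)\min\Big\{1,\frac{h_{RW}(\Psi)}{\chi_1}\Big\}.
$$

\subsection{Carpets with arbitrary projections}

\begin{corollary}
Suppose that all the $A_i$ are diagonal and that the sets $\varphi_i(K)$ are disjoint. Then $\dim_HK=\sup_\Psi\cD_{RW}(\Psi)$, where $\Psi$ runs over the nonempty sets of words of equal length.
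\end{corollary}

\begin{proof}
For these subsystems $h_2=0$, so $\dim\mu_\Psi=\cD_{RW}(\Psi)$ by \eqref{eq:LY} and \cite{OA,KK}. In the conformal and reducible cases, the proof of Theorem~\ref{thm:plane} uses only subsystems of words of equal length.
\end{proof}

\subsection{Fractal interpolation functions}

\begin{corollary}\label{cor:diag}
If all $b_i$ in \eqref{eq:F} vanish, then $\dim_H\Lambda=\max\{d,\sup_\Psi\cD_{RW}(\Psi)\}$, where $\Psi$ runs over the return systems.
\end{corollary}

\begin{proof}
As before, $\cD_{RW}(\Psi)=\dim\mu_\Psi$. By Section~\ref{sec:rep}, this number lies between $\cD(\Psi)$ and $\dim_H\Lambda$. Now apply Theorem~\ref{thm:rep}.
\end{proof}

The Markov fractal interpolation functions of \cite[Section~6.1]{BRS} are repellers of systems \eqref{eq:F} with $d=1$. The theorem stated there assumes that two of the branches have strongly expanded directions with different slopes. If all these slopes are equal to $L$, then replacing $y$ by $y-Lx$ makes every $b_i$ zero, and Corollary~\ref{cor:diag} gives the dimension in this remaining case. Theorem~\ref{thm:rep} covers all data sets and all admissible parameters at once.

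\end{document}
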